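\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{question1}{Question 1}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{cor1}{Corollary 1}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\GZip}{\mathop{\text{$G$-{\tt Zip}}}\nolimits}
\newcommand{\FF}{\mathbf F}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ncal}{\mathcal N}
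\newcommand{\Ocal}{\mathcal O}
\newcommand{\Lscr}{\mathscr L}
\newcommand{\Vscr}{\mathscr V}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\zip}{\mathrm{zip}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\vol}{vol}

\title{Counting mod $p$ automorphic forms with the stack of $G$-zips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Shimura variety of Hodge type with nonempty ordinary locus, we show that the stack of $G$-zips determines the dimension of every space of mod $p$ automorphic forms, up to a bounded factor and a fixed shift of the weight. The estimate is uniform in the weight and the level. We deduce it from a Harnack inequality on Igusa varieties, which also gives a Koecher principle for partial Igusa varieties.
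\end{abstract}

\maketitle

\section*{Introduction}

Let $S_K$ be the geometric special fiber of a Shimura variety of Hodge type, at an odd prime $p$ where the level $K$ is hyperspecial. Let $G$ be the underlying group, $P$ the parabolic of the Hodge filtration, $L$ its Levi subgroup and $T$ a maximal torus. A character $\lambda\in X^*(T)$ gives a representation $V(\lambda)$ of $L$ and a vector bundle $\Vscr(\lambda)$, whose sections over $S_K$ are the mod $p$ automorphic forms of weight $\lambda$. We exclude adjoint factors $PGL_{2,\QQ}$, so that these spaces are finite-dimensional. We fix a neat level $K_0$ and let $K\subset K_0$ vary away from $p$.

The bundles $\Vscr(\lambda)$ are pulled back along a smooth map $\zeta:S_K\to\GZip^\mu$. Koskivirta \cite{Kos19} computed their sections on this stack in the split case, and asked how the ring of all automorphic forms is built from them. The cone conjecture of Goldring--Koskivirta \cite{GK18} predicts that $S_K$ and $\GZip^\mu$ carry nonzero sections in the same weights, up to positive multiples. It was proved for Hilbert modular varieties in \cite{DK,GK18} and for several groups of small rank in \cite{GK18,GK22}. The preprint \cite{Kos24} treats Siegel varieties. This paper concerns the quantitative problem.

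\begin{question1}
How many mod $p$ automorphic forms of weight $\lambda$ and level $K$ are there?
\end{question1}

In characteristic zero the Riemann--Roch theorem gives the answer in all sufficiently regular weights. In characteristic $p$ it does so only where higher cohomology vanishes, for example in the range found in \cite{Al}. It does not count the forms whose weights are impossible in characteristic zero. The stack also seems too small for the purpose, since $\dim H^0(\GZip^\mu,\Vscr(\lambda))\leq\dim V(\lambda)$. We show that it nevertheless answers Question 1 up to a bounded factor.

Assume that $P$ is defined over $\FF_p$, as is the case when the ordinary locus is nonempty. Let $\Delta^P$ be the set of simple roots outside $L$, and $\Sigma$ its set of orbits under the Frobenius $\sigma$. The elements of $\Delta^P$ correspond to the irreducible factors of the Hermitian domain. For $a\in\Sigma$, let $d_a$ be the total dimension of the factors belonging to $a$. For a representation $V$ of $L$ and $\alpha\in a$, put
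\[
\delta_\alpha=-\frac{1}{p^{|a|}-1}\sum_{i=0}^{|a|-1}p^i\sigma^i\alpha^\vee,\qquad \Fil^c_\alpha V=\bigoplus_{\langle\chi,\delta_\alpha\rangle\geq c}V_\chi .
\]
For $c=(c_a)\in\RR^\Sigma$, let $V_{\geq c}$ be the largest $L(\FF_p)$-stable subspace of $V$ contained in $\Fil_\alpha^{c_a}V$ for all $a$ and all $\alpha\in a$. Write $V^{\zip}=V_{\geq0}$. Its $L(\FF_p)$-invariants are the sections on $\GZip^\mu$, by \cite{Kos19,IK}. If $V^{\zip}\neq0$, let $\tau_a(V)$ be the largest value of $c_a$ among the $c\in\RR^\Sigma_{\geq0}$ with $V_{\geq c}\neq0$. Finally, set
\[
\Ncal(\lambda)=\dim V(\lambda)^{\zip}\cdot\prod_{a\in\Sigma}\bigl(1+\tau_a(V(\lambda))\bigr)^{d_a},
\]
which is read as $0$ when $V(\lambda)^{\zip}=0$. This function depends only on $\GZip^\mu$.

\begin{thm1}[Th.~\ref{thmdim}]
Assume that $P$ is defined over $\FF_p$. There are a constant $C$ and a weight $\lambda_1$ such that, for all $\lambda\in X^*(T)$ and all $K\subset K_0$,
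\[
C^{-1}\,\Ncal(\lambda-\lambda_1)\ \leq\ \frac{\dim H^0(S_K,\Vscr(\lambda))}{[K_0:K]}\ \leq\ C\,\Ncal(\lambda).
\]
\end{thm1}

The estimate holds for each individual weight, including weights close to the boundary of the cone. For Siegel forms of genus two and weight $\mathrm{Sym}^n\otimes\det^l$, it says that the dimension has order $[K_0:K]\min(n,u)\,u^3$ as soon as $n$ and $u=n+(p+1)l$ exceed a constant. Theorem 1 comes from a description of the forms themselves. Over the ordinary locus, a form is an $L(\FF_p)$-equivariant function from the first Igusa cover to $V(\lambda)$.

\begin{thm2}[Th.~\ref{thmstr}]
Assume that $P$ is defined over $\FF_p$. Every mod $p$ automorphic form of weight $\lambda$ takes its values in $V(\lambda)^{\zip}$. Along the non-ordinary divisors attached to $a\in\Sigma$, its coordinates have poles of order at most $C\tau_a(V(\lambda))$.
\end{thm2}

The first assertion contains an effective form of the cone conjecture for these varieties.

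\begin{cor1}[Cor.~\ref{corcone}]
Assume that $P$ is defined over $\FF_p$. If $H^0(S_K,\Vscr(\lambda))\neq0$, then $\Vscr(m\lambda)$ has a nonzero section on $\GZip^\mu$ for $m=|L(\FF_p)|$.
\end{cor1}

We now explain the main step, for which $P$ need not be defined over $\FF_p$. The complement of the $\mu$-ordinary locus is a union of divisors $D_\alpha$, $\alpha\in\Delta^P$, and $\Sigma$ is now the set of $\sigma$-orbits of simple roots meeting $\Delta^P$. Let $Y$ be the Igusa cover of Iwahori level. For each $a\in\Sigma$ it extends to a scheme $U_a$, \'etale over $S_K$, which meets the divisors $D_\alpha$ with $\alpha\in a$. In general $Y$ has many more boundary divisors than those which lie in $U_a$.

\begin{thm3}[Th.~\ref{thmharnack}]
Suppose that Assumption \ref{ass} holds, and let $\alpha\in a\cap\Delta^P$. Let $h$ be a regular function on $Y$ with poles of order at most $c\geq0$ along the preimage of $D_\alpha$ in $U_a$. Then $h$ has a pole of order at most $Cc$ along every boundary divisor of $Y$ above any $D_\beta$, $\beta\in a\cap\Delta^P$. If $h$ vanishes along that preimage, then $h=0$.
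\end{thm3}

Assumption \ref{ass} holds if $P$ is defined over $\FF_p$, if the Hermitian domain is irreducible, or if $G_{\QQ_p}$ has no factor of type ${}^2A_{2m}$. Under it we obtain the analogue of Theorem 1 for line bundles (Th.~\ref{thmline}). When $\Sigma=\{a\}$, we also find that automorphic bundles have finite-dimensional spaces of sections over $U_a$ (Cor.~\ref{corkoecher}). For $GSp(4)$, this scheme is the Klingen locus of $p$-rank at least one used in higher Hida theory \cite{Pi}. Thus $H^0$ is finite-dimensional there before any ordinary projector is applied.

The proof of Theorem 3 follows the classical study of boundary values of Poisson integrals. A $p$-adic reductive group $J$ acts on the Igusa tower. Each boundary divisor determines a point of a flag variety of $J$, and we compute how $J$ rescales its valuation. The mean pole order of the translates of $h$ then behaves like a Poisson integral. We bound its growth by Siu's inequality, in the way degrees of rational maps are bounded in \cite{Da}. This prevents the poles from concentrating on a small part of the flag variety. Three further ingredients are borrowed. The test curves in $G$ are those of \cite{Kos19,IK}, Lemma \ref{lemlift} is a form of the Hodge--Newton decomposition, and \S\ref{seccurves} adapts the argument of Diamond--Kassaei \cite{DK}, which uses the rational curves of Tian--Xiao \cite{TX}.

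We do not compute the constants. We also do not prove Theorem 1 for vector bundles when $P$ is not defined over $\FF_p$; see Rmk.~\ref{rmklimit}.

\section{Shimura varieties and the stack of $G$-zips}

\subsection{Zip datum}\label{seczip}
Let $p>2$ and $k=\overline\FF_p$. Let $G$ be a connected reductive group over $\ZZ_p$, with a Borel pair $(B,T)$ and opposite Borel $B^+$. The positive roots are those of $B^+$, their sum is $2\rho$, and $\Delta$ is the set of simple roots. Let $\mu$ be a dominant minuscule cocharacter with centralizer $L$. Put $P=LB$, $Q=\sigma(L)B^+$ and $\Delta^P=\{\alpha\in\Delta\mid\langle\alpha,\mu\rangle=1\}$. The zip group $E\subset P_k\times Q_k$ consists of the pairs $(x,y)$ whose Levi components satisfy $\varphi(\overline x)=\overline y$, where $\varphi$ is the Frobenius. It acts on $G_k$ by $g\mapsto xgy^{-1}$, and $\GZip^\mu=[E\backslash G_k]$.

Let $\Sigma$ be the set of $\sigma$-orbits $a\subset\Delta$ for which $a^P=a\cap\Delta^P$ is nonempty. We call them \emph{types}. Let $L_0$ be the standard Levi subgroup whose simple roots are those belonging to no type. For $a\in\Sigma$, let $M_a$ be the standard Levi subgroup with simple roots $a$, and put $P_a=M_aB^+$. These groups are defined over $\ZZ_p$. With $\varpi_\alpha^\vee$ the fundamental coweights, set
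\[
d_a=\sum_{\alpha\in a^P}\langle2\rho,\varpi^\vee_\alpha\rangle,\qquad d=\sum_{a\in\Sigma}d_a=\langle2\rho,\mu\rangle .
\]

\begin{assumption}\label{ass}
If $a\in\Sigma$ and $|a^P|\geq2$, then the roots in $a$ are pairwise orthogonal.
\end{assumption}

We make this assumption throughout. A simple factor of $G_k$ contains at most one root of $\Delta^P$, so it holds if $P$ is defined over $\FF_p$.

We recall some facts from \cite[\S\S2.1, 3.1, 3.2]{Kos19} and \cite[\S3]{IK}. The $E$-orbit of $1$ is open. Its stabilizer is finite, with group of $k$-points $L_0(\FF_p)$. The orbits of codimension one are the $E\cdot s_\alpha$ for $\alpha\in\Delta^P$, and they are distinct. Let $\psi_\alpha(t)$ be the image of $\left(\begin{smallmatrix}t&1\\-1&0\end{smallmatrix}\right)$ under the homomorphism $SL_2\to G_k$ attached to $\alpha$. Then $\psi_\alpha(0)\in E\cdot s_\alpha$. For $t\neq0$ the element
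\begin{equation}\label{eqpsi}
\psi_\alpha(t)=x_{-\alpha}(-t^{-1})\,\alpha^\vee(t)\,x_\alpha(t^{-1})
\end{equation}
lies in the open orbit. The same facts apply to $(M_a,\mu)$.

\subsection{The Shimura variety}
From now on $(G,\mu)$ comes from a Shimura datum of Hodge type of dimension $d\geq1$, whose adjoint group has no factor $PGL_{2,\QQ}$. Fix a neat level $K_0$ equal to $G(\ZZ_p)$ at $p$. All levels $K\subset K_0$ have the same component at $p$. Let $S_K$ be the special fiber over $k$ of the integral canonical model \cite{Kis10}, and write $S=S_{K_0}$. The letter $C$ denotes a positive constant which depends only on the datum, $p$ and $K_0$, and may change from line to line. We write $x\asymp y$ for $C^{-1}y\leq x\leq Cy$.

The variety $S$ is finite over a Siegel variety. It is open and dense in a normal projective scheme $\overline S$, with complement of codimension at least two, and the Hodge line bundle $\omega$ extends to an ample bundle on $\overline S$ \cite{MP}. The map $\zeta:S\to\GZip^\mu$ is smooth \cite{Zh} and surjective (see \cite[\S2.5]{IK}). It is surjective on each connected component, because prime-to-$p$ Hecke correspondences permute the components transitively \cite[2.2.5]{Kis10}.

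Let $S^{\ord}$ be the preimage of the open orbit and $D_\alpha$ the preimage of $\overline{E\cdot s_\alpha}$. Put $D_a=\sum_{\alpha\in a^P}D_\alpha$ and $D=\sum_aD_a$. A positive power of $\omega$ has a section $\Ha$, defined on $\GZip^\mu$, whose zero set is $D$ \cite{KW}.

\subsection{Shtukas and the Igusa variety}\label{secig}
Put $b=\sigma(\mu)(p)^{-1}$. A \emph{shtuka} over a perfect $k$-algebra $R$ is a $G$-torsor over $W(R)$ with a Frobenius $\phi$, defined after inverting $p$, which \'etale locally has the form $\phi=gb\sigma$ with $g\in G(W(R))$. Changing the trivialization by $x\in G(W(R))$, with $x\bmod p\in P$, has the effect
\begin{equation}\label{eqconj}
g\mapsto xg\,\theta(x)^{-1},\qquad\theta(x)=\sigma\bigl(\mu(p)^{-1}x\mu(p)\bigr).
\end{equation}
The map $x\mapsto(x,\theta(x))\bmod p$ is onto $E(R)$. Hence $g\bmod p$ defines a $G$-zip. The shtuka with $g=1$ has automorphism group $J_0=L_0(\ZZ_p)$, and its isocrystal has automorphism group $J=L_0(\QQ_p)$. We use the following results, with the sign of $\mu$ normalized by the first.

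\begin{enumerate}
\item[(I1)] The Dieudonn\'e module of the universal abelian scheme, with its tensors, is a shtuka over $S^{\perf}$ whose $G$-zip is $\zeta$ \cite[\S\S5.3, 7.2]{XZ}.
\item[(I2)] Over $S^{\ord,\perf}$, the isomorphisms $\eta$ from the shtuka $g=1$ to this one form a pro-\'etale $J_0$-torsor $\pi:\Ig\to S^{\ord,\perf}$. The action of $J_0$ extends to $J$. The abelian varieties at $y$ and $jy$ are related by a $p$-power quasi-isogeny, compatible with their additional structures, which identifies $\eta_{jy}$ with $\eta_yj^{-1}$ \cite{Wo,HK}.
\item[(I3)] The group $J$ acts on $\pi_0(\Ig)$ through an abelian quotient \cite[Th.~A]{KS}.
\item[(I4)] Let $z=\nu(p)$ be central in $J$, where $\nu\in X_*(T)^\sigma$. For a large power $q$ of $p$, the map $h\mapsto(z^*h)^q$ comes from a finite self-map of $S^{\ord}$. Its degree on each component is $q^d\deg(z)$, where $\deg(z)=p^{\pm\langle2\rho,\nu\rangle}$ with a sign independent of $\nu$.
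\item[(I5)] For $x\in S(k)$, the affine Deligne--Lusztig variety parametrizing shtukas inside the isocrystal of $x$ maps to $S^{\perf}$. The map is compatible with shtukas and sends the base point to $x$ \cite[1.4.4]{Kis17}, \cite[7.2.4]{XZ}.
\end{enumerate}

Statement (I4) is Serre--Tate theory. By \cite[\S\S3, 5]{Kim}, a formal neighborhood in $S^{\ord}$ is the connected group of self-quasi-isogenies modulo automorphisms. This group is an iterated extension of universal covers of $p$-divisible groups, whose isocrystals make up the nilradical of a parabolic with Levi $L_0$. The element $z$ acts on them through the roots, and multiplication by $p$ has degree $p^n$ in height $n$. See also \cite[\S8.3]{DHKZ} for the cohomological form of the statement.

Let $\Acal=\Ocal(\Ig)$. Let $\Iw\subset J_0$ be the group of elements whose reduction lies in $B^+$. Write $B_J=T(\QQ_p)N_J$ for the $\QQ_p$-points of $B^+\cap L_0$, and $N_J^-$ for the opposite unipotent group. Haar measure on $J$ gives $J_0$ volume one.

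\section{Reduction to rank one}

The constructions of this section apply at any level. We denote by $F$ an algebraically closed extension of $k$ with a real valuation $v$, possibly trivial, and by $\Ocal$ its valuation ring. Every faithfully flat $\Ocal$-scheme of finite presentation has a section.

\subsection{An \'etale partial compactification}
Let $a$ be a $\sigma$-stable subset of $\Delta$, and $M_a$ the corresponding Levi subgroup. The \emph{height} of a root will mean the sum of its coefficients outside $a$. Let $\mathfrak g_n$ be spanned by the root vectors $e_\beta$ of height $n\neq0$. For $u=\sum u_\beta e_\beta\in\mathfrak g_n\otimes\Ocal$, put
\[
X(u)=\sum_{\langle\beta,\mu\rangle\leq0}u_\beta e_\beta,\qquad X'(u)=\sum_{\langle\beta,\mu\rangle\geq0}u_\beta^p\,\sigma(e_\beta).
\]

\begin{lemma}\label{lemlin}
For $m\in M_a(\Ocal)$, the map $u\mapsto X(u)-\Ad(m)X'(u)$ is onto $\mathfrak g_n\otimes\Ocal$.
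\end{lemma}

\begin{proof}
It is an endomorphism of a power of $\mathbf G_a$ over $\Ocal$. If $n<0$, then $X$ is the identity and the endomorphism is \'etale. If $n>0$, then $X'$ is the Frobenius followed by a linear isomorphism, and the endomorphism is finite. In both cases it is an isogeny on each fiber, hence faithfully flat.
\end{proof}

For $a\in\Sigma$, put $E_a=E\cap(P_a\times P_a)$ and
\[
U_a=S\times_{\GZip^\mu}[E_a\backslash P_a].
\]

\begin{proposition}\label{propU} \
\begin{enumerate}
\item The map $U_a\to S$ is \'etale. Its image contains the generic points of $D_a$ and does not meet $D_{a'}$ for $a'\neq a$.
\item The perfection of the preimage $U_a^{\ord}$ of $S^{\ord}$ is $\Ig/\Iw$.
\item Every $k$-point of $[E_a\backslash P_a]$ is represented by an element of $M_a$.
\item Suppose that the closed point of an $\Ocal$-point of $U_a$ lies above a generic point of $D_\alpha$. Then its image in $[E_a\backslash P_a]$ is represented by $\psi_\alpha(t)$ for some $t\in\Ocal$.
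\end{enumerate}
\end{proposition}

\begin{proof}
The group $E_a$ is smooth of dimension $\dim P_a$. Since $d\varphi=0$, the space $\Lie E$ contains $\Lie P\times0$, and $\Lie P+\Lie P_a=\Lie G$. Hence $E\times^{E_a}P_a\to G_k$ is smooth of relative dimension zero.

The group $E_a$ maps onto the zip group of $(M_a,\mu)$. The kernel acts on the fiber of $P_a\to M_a$ above $m$. On the graded pieces for the height, it acts by the translations $X(u)-\Ad(m)X'(u)$, so it is transitive by Lemma \ref{lemlin}. Thus the $E_a$-orbits are the preimages of the zip orbits in $M_a$. In particular those of codimension one are the $E_a\cdot s_\alpha$ with $\alpha\in a^P$. This proves (1) and (3). The open orbit is that of $1$, whose stabilizer has $k$-points $(B^+\cap L_0)(\FF_p)$. This gives (2).

Finally, $(\epsilon,t)\mapsto\epsilon\cdot\psi_\alpha(t)$ maps $E_a\times\mathbf A^1$ onto the open set $E_a\cdot1\cup E_a\cdot s_\alpha$. All its fibers have dimension one, so it is faithfully flat. This gives (4).
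\end{proof}

\begin{lemma}\label{lemlift}
Let $g\in G(W(\Ocal))$ have reduction in $M_a(\Ocal)$. There is a change of trivialization \eqref{eqconj}, with $x\equiv\theta(x)\equiv1\bmod p$, which moves $g$ into $M_a(W(\Ocal))$.
\end{lemma}

\begin{proof}
Suppose that $g=g'm$, with $m\in M_a(W(\Ocal))$ and $g'\equiv1\bmod p^n$, where $n\geq1$. Take $x=\prod_\beta x_\beta(p^{n_\beta}[u_\beta])$, where $\beta$ runs over the roots of nonzero height and $n_\beta=n+\max(0,\langle\beta,\mu\rangle)$. Both $x$ and $\theta(x)$ are $\equiv1\bmod p^n$, and their classes modulo $p^{n+1}$ are $X(u)$ and $X'(u)$. Hence \eqref{eqconj} adds $X(u)-\Ad(m)X'(u)$ to the class of $g'$ in $\Lie G\otimes\Ocal$. By Lemma \ref{lemlin} we can move this class into $\Lie M_a\otimes\Ocal$ and absorb it into $m$. The process converges $p$-adically.
\end{proof}

\subsection{Arcs}
An \emph{arc} is a point $y\in\Ig(F)$ whose image in $S(F)$ lies in $S(\Ocal)$. Its \emph{center} is the image of the closed point. Let $r(y)$ be the valuation at $y$ of a local equation of $D$. For $h\in\Acal$, put
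\[
v_y(h)=v(h(y)),\qquad c_h(y)=\max(0,-v_y(h)).
\]
After trivializing its shtuka over $\Ocal$, we describe $y$ by a pair $(g,\eta)$ with $g\in G(W(\Ocal))$, $\eta\in G(W(F))$ and $g=\eta\,\theta(\eta)^{-1}$.

The group $J$ preserves arcs. Indeed, good reduction is invariant under isogeny, and $S$ is finite over a Siegel variety. The quasi-isogeny of (I2) extends over $\Ocal$. Moreover, a lattice over $W(\Ocal)$ is determined by its generic fiber, because $W(\Ocal)[1/p]\cap W(F)=W(\Ocal)$. We obtain the following rule.
\begin{equation}\label{eqrule}
\parbox{0.85\textwidth}{If $\eta j^{-1}=u\eta'$ with $u\in G(W(\Ocal)[1/p])$ and $\eta'\in G(W(F))$, then $jy$ has Frobenius $u^{-1}\phi u$ and trivialization $\eta'$.}
\end{equation}

\begin{lemma}\label{lembasic}
For each $h\in\Acal$, the function $c_h$ is bounded by a multiple of $r$. For $j$ in a fixed compact subset of $J$, the number $r(jy)$ is bounded by a fixed multiple of $r(y)$.
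\end{lemma}

\begin{proof}
A function on $S^{\ord}$ has a pole of finite order along $D$, and $h$ is integral over the ring of such functions. This gives the first assertion. Choose sections $s_i$ which generate the bundle containing a suitable power $\Ha^n$. Then $r\asymp\max_ic_{s_i/\Ha^n}$. Now apply the first assertion to the translates of the $s_i/\Ha^n$ by the given compact set, which are finite in number.
\end{proof}

\begin{definition}
An arc is \emph{standard of type $a$} if it can be described by a pair $(g,\eta)$ with both entries in $M_a$.
\end{definition}

For such an arc, $g\bmod p$ defines an $\Ocal$-point of $U_a$ which extends the image of $y$ in $\Ig/\Iw$.

\begin{lemma}\label{lemstd}
An arc centered at a generic point of $D_a$ has a $J_0$-translate which is standard of type $a$.
\end{lemma}

\begin{proof}
Its $\Ocal$-point of $S$ lifts to $U_a$. By Prop.~\ref{propU} and Lemma \ref{lemlift}, we may assume that $g\in M_a(W(\Ocal))$ and $g\equiv\psi_\alpha(t)\bmod p$, with $t\neq0$. Now work over $F$ and inside $M_a$. We can change $g$ to an element $\equiv1\bmod p$. Lemma \ref{lemlift}, applied to the group $M_a$ and the empty set of roots, moves it into $T$. Lang's theorem then moves it to $1$. So there is a trivialization in $M_a(W(F))$, and it differs from $\eta$ by an element of $J_0$.
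\end{proof}

\subsection{The action of the Borel subgroup}
For $a\in\Sigma$, define a function on $J=J_0T(\QQ_p)N_J$ by
\[
\chi_a(\gamma tn)=\prod_{\alpha\in a}|\alpha(t)|^{-1/|a^P|}.
\]
The character $-\sum_{\alpha\in a}\alpha$ is dominant for $L_0$. Thus $\chi_a(j)^{|a^P|}=\|je\|$, where $e$ is a primitive highest weight vector in the corresponding Weyl module over $\ZZ_p$. It follows that
\begin{equation}\label{eqconvex}
\chi_a(t\gamma)\leq\chi_a(t)\quad\text{if $\gamma\in J_0$ and $|\beta(t)|\geq1$ for all simple roots $\beta$ of $L_0$.}
\end{equation}
Choose $s\geq1$ such that $\sigma^s$ acts trivially on $X^*(T)$, and put $b_s=b\,\sigma(b)\cdots\sigma^{s-1}(b)$. This element is central in $J$, and $\chi_a(b_s)=p^{-s}$ for every $a$. Let $\Lambda$ be the group of $\nu(p)$ with $\nu\in nX_*(T)^\sigma$. We take $n$ so divisible that $\Lambda\subset b_s^{\ZZ}Z(M_a)(\QQ_p)$ for every $a$.

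\begin{proposition}\label{propborel}
Let $y$ be a standard arc of type $a$.
\begin{enumerate}
\item For $j\in B_J$, the arc $jy$ is standard of type $a$.
\item For $j\in\Lambda N_J$, one has $r(jy)=\chi_a(j)r(y)$. If $y$ is centered at a generic point of $D_a$, then so is $jy$.
\item For $j\in J$, one has $r(jy)\leq C\chi_a(j)r(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j=\exp(Y)\in N_J$. The element $Y'=\Ad(\eta)Y$ is a sum of root vectors of positive height, and it satisfies $\sigma(Y')=\Ad(gb)^{-1}Y'$. On the span of these root vectors, $\Ad(gb)^{-1}$ has coefficients in $W(\Ocal)$. Scale $Y'$ so that its coordinates lie in $W(F)$. By induction, each vector of Teichm\"uller coefficients satisfies an equation $\xi^{(p)}=A\xi+\xi'$ with $A$ and $\xi'$ integral, and is therefore integral. Hence $u=\eta j^{-1}\eta^{-1}$ lies in $G(W(\Ocal)[1/p])$. It commutes with $\phi$, so by \eqref{eqrule} the arc $jy$ is described by the same pair $(g,\eta)$.

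The same conclusion holds for $j\in Z(M_a)(\QQ_p)$, with $u=j^{-1}$. Next, write $\phi^s=u\sigma^s$. Then $\eta b_s=u\,\sigma^s(\eta)$, so $b_s^{-1}y$ is described by $(\sigma^sg,\sigma^s\eta)$, and $r$ is multiplied by $p^s$. Likewise $b_sy$ is described by $(\sigma^{-s}g,\sigma^{-s}\eta)$. This proves the formula in (2).

In each of these cases, the new Dieudonn\'e lattice at the closed point is the image of the old one under an automorphism of the isocrystal or a power of $\phi$. Automorphisms of an isocrystal do not change under extension of algebraically closed fields. So the reductions of $y$ and $jy$ are defined over the same algebraically closed subfields of the residue field. Their centers therefore have the same dimension, which completes (2).

Now let $j\in T(\QQ_p)$. The Witt vector affine Grassmannian of $M_a$ is ind-proper \cite{BS}. Hence $\eta j^{-1}=u\eta'$ as in \eqref{eqrule}, with $u$ and $\eta'$ in $M_a$. The new Frobenius lies in the double coset of $b$ in $M_a$ over $F$. It does so over $\Ocal$ as well, because minuscule Schubert cells are closed. This proves (1). Finally, $J$ is the product of a compact set and $\Lambda N_J$, so (3) follows from (2) and Lemma \ref{lembasic}.
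\end{proof}

\subsection{Rational curves}\label{seccurves}
Let $\Val_a$ be the set of maps $v_y$, where $y$ is an arc centered at a generic point of $D_a$ and $r(y)=1$. These are the extensions to $\Acal$ of the valuations of the components of $D_a$. Those above one component form one $J_0$-orbit. For $\alpha\in a^P$, let $\Val^+_\alpha\subset\Val_a$ consist of the extensions of the valuations of the components of $U_a\times_SD_\alpha$. Put
\[
\pol_a(h)=\max_{v\in\Val_a}\max(0,-v(h)),\qquad\pol^+_\alpha(h)=\max_{v\in\Val^+_\alpha}\max(0,-v(h)).
\]

\begin{proposition}\label{propcurves}
Let $h\in\Acal^{\Iw}$ and $\alpha\in a^P$. Then $c_h(y)\leq C\pol^+_\alpha(h)\,r(y)$ for every standard arc $y$ of type $a$.
\end{proposition}

\begin{proof}
Replacing $h$ by a $p$-power, we may assume that it is a function on $U_a^{\ord}$. Then $1$ and $h$ are sections of $\Ocal(\Pi)$ on $U_a$, where $\Pi=\sum_{\beta\in a^P}\pol^+_\beta(h)D_\beta$. Since $y$ gives an $\Ocal$-point of $U_a$, it is enough to show that the numbers $\pol_\beta^+(h)$ are comparable. We may assume that $n=|a^P|\geq2$. Put $f=|a|$ and $q=p^f$. By Assumption \ref{ass}, the group $M_a^{\mathrm{ad}}$ is the restriction of scalars of $PGL_2$ from $W(\FF_q)$.

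An $M_a$-shtuka gives homothety classes of rank two lattices $\Xi_i$, indexed by the roots $\sigma^i\alpha$. The classes $\phi^{-i}\Xi_i$, for $i\in\ZZ$, all lie in the same tree. The $i$-th and $(i+1)$-st are adjacent if $\sigma^i\alpha\in a^P$, and equal otherwise. Removing repetitions gives a path $(z_l)_{l\in\ZZ}$ with $z_{l+n}=\phi^{-f}z_l$. Choose representatives $z_{l-1}\supset z_l$ of colength one, and put $\Lscr_l=z_{l-1}/z_l$. Let $H_l$ be the divisor of the map $p:\Lscr_l\to\Lscr_{l+1}$. It is the locus where the path turns back at $z_l$.

This map compares two lines in $z_l/pz_l$ and depends only on the $M_a$-zip. Up to a power of Frobenius, it is a diagonal entry of a product $g_\beta\,\varphi(g_{\sigma^{-1}\beta})\cdots$, where $\beta\in a^P$ labels the edge from $z_l$ to $z_{l+1}$, and the product stops before the preceding root of $a^P$. Thus $H_l$ is a fixed positive multiple of $D_\beta$, and $H_{l+n}=q^{-1}H_l$. We can therefore write $\Pi=\sum_{l\bmod n}\gamma_lH_l$, with $\gamma_l\geq0$ and $\gamma_{l+n}=q\gamma_l$.

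Fix $l$. By the definition of $\Pi$, there is a $k$-point of $U_a$ on $H_l$ at which the sections $1$ and $h$ do not both vanish. Its shtuka reduces to $M_a$, by Prop.~\ref{propU}(3) and Lemma \ref{lemlift}. There $z_{l-1}$ and $z_{l+1}$ are the same vertex. Let $z_l$ vary among the neighbors of this vertex, and let the $z_{l+mn}$ vary accordingly. As $n\geq2$, this is a family of $M_a$-shtukas over $\PP^{1,\perf}$ inside a fixed isocrystal. By (I5) it gives a curve in $S^{\perf}$, which lifts to $U_a$ through our point. Hence $\Pi$ has nonnegative degree on it.

On this curve $\deg\Lscr_l=1$ and $\deg\Lscr_{l+1}=-1$, while the bundles in the other classes modulo $n$ are constant. So $\gamma_{l-1}-2\gamma_l+\gamma_{l+1}\geq0$. The sequence $(\gamma_l)$ is thus convex, and it tends to $0$ at $-\infty$. It is therefore nondecreasing, and $\gamma_0\leq\gamma_1\leq\dots\leq\gamma_n=q\gamma_0$.
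\end{proof}

\section{A Harnack inequality}

\subsection{Mean pole orders}
Let $Z_i$ be the irreducible components of $D\subset S$. Let $a(i)$ be the type of $Z_i$, and put $m_i=\overline Z_i\cdot\omega^{d-1}>0$. By Lemma \ref{lemstd}, we can fix standard arcs $y_i$ of type $a(i)$, centered at the generic point of $Z_i$, with $r(y_i)=1$. For $h\in\Acal$ and $j\in J$, put
\[
\Theta_a(h,j)=\sum_{a(i)=a}m_i\int_{J_0}c_h(j\gamma y_i)\,d\gamma,\qquad R(j)=\sup_{i,\,\gamma\in J_0}r(j\gamma y_i).
\]

\begin{proposition}\label{propsiu} \
\begin{enumerate}
\item For all $h\in\Acal$ and $j\in J$, one has $\Theta_a(h,j)\leq C\,R(j)\,\Theta_a(h,1)$.
\item If $h$ is not a zero divisor, then $\sum_{a(i)=a}m_i\int_{J_0}v_{\gamma y_i}(h)\,d\gamma\leq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove both statements with the sums taken over all types. For (2), the norm of a $p$-power of $h$ is a regular function on $S^{\ord}$. Its divisor on $\overline S$ has degree zero with respect to $\omega^{d-1}$, and its part outside $D$ is effective. This gives the inequality.

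For (1), put $\pi_j=\pi\circ j^{-1}$. Choose an open subgroup $J'\subset J_0\cap jJ_0j^{-1}$ fixing $h$, and let $X$ be a connected component of $\Ig/J'$. Choose a normal projective model of $X$ on which $h$, $\pi$ and $\pi_j$ are morphisms to $\PP^1$, $\overline S$ and $\overline S$. On it we have nef classes $A=h^*\Ocal(1)$, $H=\pi^*\omega$ and $H_j=\pi_j^*\omega$. By Siu's inequality \cite[Th.~2.2.15]{La}, whose proof is valid in any characteristic, the class $d\,(A\cdot H^{d-1}/H^d)H-A$ is pseudo-effective. Intersecting with $H_j^{d-1}$ gives
\begin{equation}\label{eqsiu}
\frac{A\cdot H_j^{d-1}}{\deg\pi_j}\ \leq\ d\cdot\frac{A\cdot H^{d-1}}{H^d}\cdot\frac{H\cdot H_j^{d-1}}{\deg\pi_j}.
\end{equation}

The boundary divisors of $X$ which are not contracted by $\pi_j$ are given by the arcs $j\gamma y_i$ lying on $X$. If $Z_i$ lies in the component of $S$ containing $\pi_j(X)$, let $w_X$ be the measure of the set of $\gamma$ with $j\gamma y_i\in X$. By (I3), the arcs $j\gamma y_i$ and $\gamma jy_i$ lie on the same component. So $w_X$ is the mass of $X$ in its $J_0$-orbit in $\pi_0(\Ig)$, and it depends on neither $i$ nor $j$. Within this set of $\gamma$, a divisor of ramification index $e$ and residue degree $f$ over $Z_i$ occurs with probability $ef/\deg\pi_j$.

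We now apply the projection formula. For the polar divisor of $h$, it shows that the contribution of $X$ to $\sum_a\Theta_a(h,j)$ is $w_X$ times the left side of \eqref{eqsiu}. For the divisor of $\pi^*\Ha$, it shows that the last factor in \eqref{eqsiu} is at most $CR(j)$. Also $H^d\asymp\deg\pi$. Multiplying \eqref{eqsiu} by $w_X$ and summing over $X$ gives (1) for the sum over all types.

To isolate the type $a$, choose $z\in\Lambda$, central in $J$, with $\chi_a(z)=1$ and $\chi_{a'}(z)<1$ for $a'\neq a$. By Prop.~\ref{propborel}(2), it permutes the $J_0$-orbits in each $\Val_{a'}$, up to the factor $\chi_{a'}(z)$. Replacing $z$ by a power, we may assume that it fixes each orbit. Passing from $h$ to $(z^n)^*h$ then multiplies all the terms of type $a'$ by $\chi_{a'}(z)^n$. Letting $n\to\infty$ proves both statements.
\end{proof}

Fix $a\in\Sigma$. Choose $t\in\Lambda$ with $|\beta(t)|=1$ for $\beta\in a$ and $|\beta(t)|>1$ for $\beta\in\Delta\setminus a$. Then $\chi_a(t)=1$ and $\chi_{a'}(t)\leq1$ for all $a'$, and conjugation by $t$ contracts $N_J^-$. By \eqref{eqconvex} and Prop.~\ref{propborel}(3), the numbers $R(t^n)$ are bounded for $n\geq0$.

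\begin{lemma}\label{lemrec}
There are a compact open set $\Omega\subset J$ and $\varepsilon>0$ such that, for all $h\in\Acal$ and $n\geq0$,
\[
\int_\Omega\Theta_a(h,gt^n)\,dg\ \geq\ \varepsilon\,\Theta_a(h,1).
\]
\end{lemma}

\begin{proof}
Whenever $v_{gy_{i'}}=v_{y_i}$ for some $g\in J$, fix one such element $g_{i,i'}$. Let $\Omega$ be the union of the finitely many double cosets $J_0g_{i,i'}J_0$.

Let $a(i)=a$ and $\gamma\in\Iw$. The Iwahori decomposition gives $t^n\gamma\in J_0t^nN_J$. By Prop.~\ref{propborel}(2), the arc $t^n\gamma y_i$ has the same valuation as $\gamma'y_{i'}$, for some $i'$ and some $\gamma'\in J_0$. In particular $g_{i,i'}$ is defined, and
\[
\int_\Omega c_h(gt^n\gamma y_i)\,dg=\int_\Omega c_h(gy_{i'})\,dg\ \geq\int_{J_0}c_h(g\,g_{i,i'}y_{i'})\,dg=\int_{J_0}c_h(gy_i)\,dg .
\]
Integrating over $\gamma\in\Iw$ gives the result, with $\varepsilon$ the volume of $\Iw$.
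\end{proof}

\subsection{The inequality}
We add an index $K$ to denote objects of level $K$.

\begin{theorem}\label{thmharnack}
Let $K\subset K_0$, $h\in\Acal_K$, $a\in\Sigma$ and $\alpha\in a^P$.
\begin{enumerate}
\item One has $\pol_a(h)\leq C\pol_\alpha^+(h)$.
\item If $v(h)>0$ for all $v\in\Val^+_\alpha$, then $h=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $h$ lives on a finite \'etale cover of $\Ig/\Iw$. Let $h_1,h_2,\dots$ be the coefficients of its characteristic polynomial. For a valuation $v$ of the base, the minimum of $w(h)$ over the extensions $w$ of $v$ is $\min_lv(h_l)/l$. So it suffices to treat the $h_l$, and we may assume that $K=K_0$ and $h\in\Acal^{\Iw}$.

Put $c=\pol^+_\alpha(h)$. By Prop.~\ref{propborel}(1) and Prop.~\ref{propcurves},
\begin{equation}\label{eqgood}
c_h(jy_i)\leq Cc\,r(jy_i)\qquad\text{for $j\in\Iw B_J$ and $a(i)=a$.}
\end{equation}
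Let $\Omega$ and $\varepsilon$ be as in Lemma \ref{lemrec}. By Lemma \ref{lembasic} and Prop.~\ref{propsiu}(1), there is a constant $C_1$ such that
\begin{equation}\label{eqbad}
\Theta_a(h',gt^n)\leq C_1\Theta_a(h',1)\qquad\text{for all $h'\in\Acal$, $g\in\Omega$ and $n\geq0$.}
\end{equation}
The big cell $N_J^-B_J$ has full measure, and $t$ contracts $N_J^-$. Hence there is a power $g_0$ of $t$ such that the set $\Omega'=\{g\in\Omega\mid g_0g\in\Iw B_J\}$ has complement of measure at most $\varepsilon/2C_1$ in $\Omega$. The element $g_0$ does not depend on $h$. Put $h'=g_0^*h$.

Let $g\in\Omega'$, and let $\gamma\in J_0$ lie in the big cell. Then $t^n\gamma B_J$ tends to the base point of $J/B_J$. As $\Iw B_J$ is open, it contains $g_0gt^n\gamma$ for large $n$. The numbers $r(g_0gt^n\gamma y_i)$ are bounded, so \eqref{eqgood} gives $\limsup_nc_{h'}(gt^n\gamma y_i)\leq Cc$. By Lemma \ref{lembasic}, the functions $c_{h'}(gt^n\gamma y_i)$ are bounded uniformly in $g$, $n$ and $\gamma$. Fatou's lemma yields
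\[
\limsup_{n\to\infty}\int_{\Omega'}\Theta_a(h',gt^n)\,dg\leq Cc .
\]
We bound the integral over $\Omega\setminus\Omega'$ by \eqref{eqbad}. Lemma \ref{lemrec} then gives
\[
\varepsilon\,\Theta_a(h',1)\leq Cc+\tfrac{\varepsilon}{2}\,\Theta_a(h',1).
\]
Thus $\Theta_a(h',1)\leq Cc$. By Prop.~\ref{propsiu}(1), we also get $\Theta_a(h,1)=\Theta_a(h',g_0^{-1})\leq Cc$. Since $h$ is $\Iw$-invariant, $\pol_a(h)\leq C\Theta_a(h,1)$. This proves (1).

For (2), let $X\subset\Ig/\Iw$ be the union of the components on which $h\neq0$, and suppose that $X$ is nonempty. Let $h''$ be equal to $h$ on $X$ and to $1$ elsewhere. By (1), we have $v(h'')\geq0$ for all $v\in\Val_a$. By Prop.~\ref{propsiu}(2), equality holds for all of them. The hypothesis then implies that no element of $\Val_\alpha^+$ lies on $X$. By (1) again, no function supported on $X$ has a pole of type $a$. But $X$ maps onto a component of $S^{\ord}$, and that component carries functions with a pole along $D_\alpha$. This is a contradiction.
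\end{proof}

\begin{corollary}\label{corkoecher}
Assume that $\Sigma=\{a\}$. For every vector bundle $\mathscr F$ on $S_K$, the space $H^0(U_{a,K},\mathscr F)$ is finite-dimensional.
\end{corollary}

\begin{proof}
As $D$ supports an ample divisor, $\mathscr F$ embeds in a sum of copies of $\Ocal(nD)$ for some $n$. A section of $\Ocal(nD)$ on $U_{a,K}$ is a function on $U_{a,K}^{\ord}$ with $\pol_a\leq Cn$. So it has bounded poles along all the divisors of the normalization of $\overline S_K$ in $U_{a,K}^{\ord}$, which is projective.
\end{proof}

\section{The case of line bundles}

\subsection{A comparison lemma}
The following lemma lets us pass from asymptotic statements to statements about a single weight.

\begin{lemma}\label{lemfrob}
Let $X$ be a smooth quasi-projective $k$-scheme of pure dimension $n$, with an ample line bundle. Let $\mathscr A$ be a sufficiently large power of this bundle, with exponent divisible by $p$. For every finite \'etale cover of $X$ and every line bundle $\Lscr$ on it,
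\[
h^0(\Lscr^p\otimes\mathscr A)\leq p^nh^0(\Lscr\otimes\mathscr A),\qquad h^0(\Lscr^p\otimes\mathscr A^{-1})\geq p^nh^0(\Lscr\otimes\mathscr A^{-1}).
\]
\end{lemma}

\begin{proof}
Write $\mathscr A=\mathscr A_0^p$. The absolute Frobenius gives a bundle $\Fr_*\Ocal_X$ of rank $p^n$. For $\mathscr A_0$ large, global generation gives injections $(\mathscr A_0^{-1})^{\oplus p^n}\to\Fr_*\Ocal_X\to\mathscr A_0^{\oplus p^n}$ and $\mathscr A_0^2\to\mathscr A$. The projection formula then gives injections $\Fr_*\mathscr A\to\mathscr A^{\oplus p^n}$ and $(\mathscr A^{-1})^{\oplus p^n}\to\Fr_*\mathscr A^{-1}$. These pull back to the cover, since $\Fr_*$ commutes with \'etale base change. Tensor with $\Lscr$ and take sections.
\end{proof}

\subsection{The Hilbert function}
For $c\in\RR_{\geq0}^\Sigma$, let $N_K(c)$ be the dimension of the space of functions $h$ on $S_K^{\ord}$ with $\pol_a(h)\leq c_a$ for all $a$.

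\begin{proposition}\label{prophilb}
One has $N_K(c)\leq C[K_0:K]\prod_a(1+c_a)^{d_a}$. If all $c_a\geq C$, then $N_K(c)\geq C^{-1}[K_0:K]\prod_ac_a^{d_a}$.
\end{proposition}

\begin{proof}
For $c\in\RR^\Sigma_{>0}$, put $\vol_K(c)=\limsup_mN_K(mc)/m^d$. This function is nondecreasing and homogeneous of degree $d$, hence continuous. The divisor of $\Ha$ lies between $D$ and $CD$, and $\omega$ is ample on $\overline S_K$. Hence $\vol_K(1,\dots,1)\asymp[K_0:K]$.

Let $z=\nu(p)\in\Lambda$ be central in $J$. By Prop.~\ref{propborel}(2), we have $\pol_a(z^*h)=\chi_a(z)\pol_a(h)$. Write $\chi(z)c=(\chi_a(z)c_a)_a$. By (I4), we can choose $q^d\deg(z)$ functions on $S_K^{\ord}$ which are linearly independent over the image of $h\mapsto(z^*h)^q$. If $c'$ bounds their poles, then
\[
N_K(q\chi(z)c+c')\geq q^d\deg(z)N_K(c).
\]
So $\vol_K(\chi(z)c)\geq\deg(z)\vol_K(c)$. Applying this to $z^{-1}$ shows that equality holds. Taking for $z$ a power of $b_s$, we see from homogeneity that the sign in (I4) is $+$. For $\alpha\in a$ we have $\langle2\rho,\varpi_\alpha^\vee\rangle=d_a/|a^P|$, and therefore
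\[
\deg(z)=p^{\langle2\rho,\nu\rangle}=\prod_a\chi_a(z)^{d_a}.
\]
The elements $\chi(z)$ form a cocompact subgroup of $\RR_{>0}^\Sigma$, which does not depend on $K$. We conclude that $\vol_K(c)\asymp[K_0:K]\prod_ac_a^{d_a}$.

Finally, apply Lemma \ref{lemfrob} to $S$, with $\mathscr A=\Ocal(A)$ and $A$ the divisor of a power of $\Ha$. For any divisor $Z$ on $S_K$ and any $e\geq0$, iteration gives $h^0(Z-A)\leq p^{-ed}h^0(p^eZ)\leq h^0(Z+A)$. Hence $N_K(c)\leq\vol_K(c+C)$ and $N_K(c+C)\geq p^{-d}\vol_K(c)$. The result follows.
\end{proof}

A fixed power of every automorphic line bundle has the form $\Ocal(\sum c_\alpha D_\alpha)$, because the stabilizer of the open orbit is finite.

\begin{theorem}\label{thmline}
Let $(c_\alpha)\in\ZZ^{\Delta^P}$. Put $\Lscr=\Ocal(\sum c_\alpha D_\alpha)$ and $c_a=\min_{\alpha\in a^P}c_\alpha$. If some $c_a$ is negative, then $H^0(S_K,\Lscr)=0$. Otherwise
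\[
\dim H^0(S_K,\Lscr)\leq C[K_0:K]\prod_{a\in\Sigma}(1+c_a)^{d_a},
\]
and the two sides are comparable as soon as all $c_a\geq C$.
\end{theorem}

\begin{proof}
The vanishing is Th.~\ref{thmharnack}(2). By Th.~\ref{thmharnack}(1), the dimension lies between $N_K(c)$ and $N_K(Cc)$. Now apply Prop.~\ref{prophilb}.
\end{proof}

\section{Automorphic vector bundles}

In this section $P$ is defined over $\FF_p$. Then $L_0=L$ and $a^P=a$. Put $\Gamma=L(\FF_p)$. The open stratum of $\GZip^\mu$ is the classifying stack of $\Gamma$. Let $\Bcal_K\subset\Acal_K$ be the ring of functions on the resulting $\Gamma$-cover of $S_K^{\ord}$. Let $\Bcal_K(c)$ be the subspace defined by $\pol_a\leq c_a$ for all $a$. We use the notation $\Fil_\alpha^c$, $V_{\geq c}$, $V^{\zip}$, $\tau_a$ and $\Ncal$ of the introduction.

\subsection{The values of an automorphic form}
Let $V$ be a finite-dimensional representation of $L$, with associated bundle $\Vscr$. Then $H^0(S_K^{\ord},\Vscr)=(V\otimes\Bcal_K)^\Gamma$.

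\begin{lemma}\label{lemreg}
A section $f\in(V\otimes\Bcal_K)^\Gamma$ is regular along $D_\alpha$ if and only if $v(\ell(f))>-c$ for all $v\in\Val_\alpha^+$, all $c\in\RR$ and all linear forms $\ell$ vanishing on $\Fil_\alpha^cV$.
\end{lemma}

\begin{proof}
Every component of $D_\alpha$ lies below some $v_y\in\Val^+_\alpha$, so we may test regularity along the corresponding arcs. By Prop.~\ref{propU}(4), the zip of such an arc is $\psi_\alpha(t)$, and its trivialization is an element $\epsilon\in E_a(F)$ with $\epsilon\cdot1=\psi_\alpha(t)$. The curve $\psi_\alpha$ is transverse to $\overline{E\cdot s_\alpha}=\overline{Bs_\alpha B^+}$, so $v(t)=1$.

Choose $\delta\in T(F)$ with $\delta\varphi(\delta)^{-1}=\alpha^\vee(t)$. Since $\delta_\alpha-p\sigma\delta_\alpha=\alpha^\vee$, we have $v(\chi(\delta))=\langle\chi,\delta_\alpha\rangle$ for every character $\chi$. The outer factors in \eqref{eqpsi} lie in the unipotent radicals of $P$ and $Q$. Hence the Levi component of $\epsilon$ is $\delta\gamma$, with $\gamma\in(B^+\cap L)(\FF_p)$. The section is regular along $y$ if and only if $\delta\gamma f(y)\in V\otimes\Ocal$. This is the stated condition for $\gamma f(y)$. Positive roots of $L$ pair nonnegatively with $\delta_\alpha$, so $\gamma$ preserves the filtration and may be dropped.
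\end{proof}

\begin{theorem}\label{thmstr}
If $V^{\zip}=0$, then $H^0(S_K,\Vscr)=0$. Otherwise put $\tau=(\tau_a(V))_a$. For every $c\in\RR_{\geq0}^\Sigma$,
\[
\bigl(V_{\geq c}\otimes\Bcal_K(c)\bigr)^\Gamma\ \subset\ H^0(S_K,\Vscr)\ \subset\ \bigl(V^{\zip}\otimes\Bcal_K(C\tau)\bigr)^\Gamma .
\]
\end{theorem}

\begin{proof}
The first inclusion follows from Lemma \ref{lemreg}. Let $f\in H^0(S_K,\Vscr)$. If $\ell$ vanishes on $\Fil^0_\alpha V$, then $\ell(f)=0$, by Lemma \ref{lemreg} and Th.~\ref{thmharnack}(2). So the values of $f$ lie in every $\Fil_\alpha^0V$. Their span is $\Gamma$-stable, hence contained in $V^{\zip}$.

Let $n$ be the largest value of $\pol_a(\ell(f))$ over all linear forms $\ell$, and suppose that $n>0$. The forms with $\pol_a(\ell(f))<n$ make up a proper $\Gamma$-stable subspace $W\subset V^*$. It contains the forms vanishing on $V^{\zip}$. With $C$ the constant of Th.~\ref{thmharnack}(1), it also contains the forms vanishing on $\Fil_\alpha^{n/C}V$, for each $\alpha\in a$. Thus the annihilator of $W$ is a nonzero $\Gamma$-stable subspace of $V^{\zip}\cap\bigcap_{\alpha\in a}\Fil_\alpha^{n/C}V$. This shows that $\tau_a(V)\geq n/C$.
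\end{proof}

The space $\bigoplus_\lambda V(\lambda)$ is an integral domain, and $V(\lambda)_{\geq c}\cdot V(\lambda')_{\geq c'}\subset V(\lambda+\lambda')_{\geq c+c'}$.

\begin{corollary}\label{corcone}
If $H^0(S_K,\Vscr(\lambda))\neq0$, then $H^0(\GZip^\mu,\Vscr(|\Gamma|\lambda))\neq0$. If moreover $\tau_a(V(\lambda))=0$ for all $a$, then every form of weight $\lambda$ is locally constant on the Igusa cover.
\end{corollary}

\begin{proof}
There is a nonzero $e\in V(\lambda)^{\zip}$. Its norm $\prod_{\gamma\in\Gamma}\gamma e$ is a nonzero invariant in $V(|\Gamma|\lambda)^{\zip}$. It defines a section on the open stratum, which extends by Lemma \ref{lemreg}, since $\zeta$ is smooth and surjective. For the second assertion, the elements of $\Bcal_K(0)$ are integral over $\Ocal(\overline S_K)$.
\end{proof}

\subsection{The dimension}

\begin{theorem}\label{thmdim}
There is a weight $\lambda_1$ such that, for all $\lambda\in X^*(T)$ and $K\subset K_0$,
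\[
C^{-1}[K_0:K]\,\Ncal(\lambda-\lambda_1)\leq\dim H^0(S_K,\Vscr(\lambda))\leq C[K_0:K]\,\Ncal(\lambda).
\]
\end{theorem}

\begin{proof}
Choose $x\in\Bcal_{K_0}$ whose $\Gamma$-translates form a basis at the generic points of $S$. Let $c_0$ bound its poles. The map $h\mapsto(\mathrm{Tr}(h\cdot\gamma x))_{\gamma\in\Gamma}$ is injective, so $\dim\Bcal_K(c)\leq|\Gamma|N_K(c+c_0)$. The upper bound follows from Th.~\ref{thmstr} and Prop.~\ref{prophilb}.

The map $e\otimes h\mapsto h\sum_\gamma\gamma e\otimes\gamma x$ is also injective, for $e\in V$ and $h$ a function on $S_K^{\ord}$. By the same two results, there is a constant $c_1$ such that, for every $V$ and all $c\in\RR^\Sigma_{\geq0}$,
\begin{equation}\label{eqlow}
\dim H^0(S_K,\Vscr)\geq C^{-1}[K_0:K]\,\dim V_{\geq c+c_1}\prod_a(1+c_a)^{d_a}.
\end{equation}

Sections of $\Vscr(\lambda)$ are sections of a line bundle $\Lscr(\lambda)$ on the flag space of $S_K$ \cite[\S1.3]{Kos19}. Take a regular $L$-dominant weight, and add a large multiple of the weight of $\omega$. The resulting weight is ample on the flag space of $S$. Since $\Ha$ vanishes along $D$, all the weights of the corresponding representation pair positively with every $\delta_\alpha$. Let $\lambda_1$ be a large multiple of it, such that Lemma \ref{lemfrob} applies to $\Lscr(\lambda_1)$ and $V(\lambda_1)_{\geq c_1}$ contains a nonzero element $e_0$.

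Suppose that $V(\lambda)^{\zip}\neq0$, and put $\tau=(\tau_a(V(\lambda)))_a$. For each $a$, choose a nonzero $e_a\in V(\lambda)_{\geq c}$, where $c_a=\tau_a$ and the other entries of $c$ are zero. Fix a power $q>|\Sigma|$ of $p$ and a nonzero $e\in V(\lambda)^{\zip}$. Multiplication by $e_0\,e^{q-1-|\Sigma|}\prod_ae_a$ embeds $V(\lambda)^{\zip}$ into $V(q\lambda+\lambda_1)_{\geq\tau+c_1}$. By \eqref{eqlow} and Lemma \ref{lemfrob},
\[
[K_0:K]\,\Ncal(\lambda)\leq C\dim H^0(S_K,\Vscr(q\lambda+\lambda_1))\leq C\dim H^0(S_K,\Vscr(\lambda+\lambda_1)).
\]
Replacing $\lambda$ by $\lambda-\lambda_1$ gives the lower bound.
\end{proof}

\begin{rmk}\label{rmklimit}
The essential use of the rationality of $P$ is in Lemma \ref{lemreg}. Without it, the factor $x_\alpha(t^{-1})$ in \eqref{eqpsi} need not lie in the unipotent radical of $Q$. Regularity along $D_\alpha$ is then no longer described by a filtration of $V$ defined over $k$.
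\end{rmk}

\section{The symplectic case}

\subsection{Arbitrary genus}
Let $G=GSp(2g)$ with $g\geq2$. There is one type $a$, and $d_a=g(g+1)/2$. Identify the weights with those of $GL_g$ in such a way that the standard representation gives the Hodge bundle. Then $\Fil^cV$ is the sum of the weight spaces of the $(n_1,\dots,n_g)$ with $n_g\geq(p-1)c$. The canonical differentials at a cusp give a point of the Igusa cover. Hence Th.~\ref{thmstr} says that all Fourier coefficients of a mod $p$ Siegel form lie in
\[
V^{\zip}=\bigcap_{\gamma\in GL_g(\FF_p)}\gamma\Fil^0V .
\]

The scheme $U_a$ parametrizes abelian varieties $A$ with a chain of multiplicative subgroups $H_1\subset\dots\subset H_{g-1}\subset A[p]$, where $H_i$ has order $p^i$. Its complement in the normalization of $S_K$ in $U_a$ contains a divisor. Corollary \ref{corkoecher} is therefore not a consequence of normality.

\subsection{Genus two}
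Let $g=2$ and $V=\mathrm{Sym}^n\otimes\det^l$, and put $u=n+(p+1)l$. Identify $V$ with the binary forms of degree $n$. The subspace $V_{\geq c}$ consists of the forms vanishing to order at least $(p-1)c-l$ at each of the $p+1$ points of $\PP^1(\FF_p)$. Thus $V^{\zip}=0$ if $u<0$. If $u\geq0$, then
\[
\dim V^{\zip}=1+\min(n,u),\qquad\tau_a(V)=\frac1{p-1}\Bigl\lfloor\frac u{p+1}\Bigr\rfloor .
\]

\begin{corollary}
For $n,u\geq C$, the space of mod $p$ Siegel forms of genus two, level $K$ and weight $\mathrm{Sym}^n\otimes\det^l$ has dimension $\asymp[K_0:K]\min(n,u)\,u^3$.
\end{corollary}

For fixed $l$ of either sign, this grows like $n^4$. In characteristic zero the dimension is $O(n^3)$ by \cite{Ts}, and it is zero for $l<0$.

\begin{thebibliography}{DHKZ}
\bibitem[Al]{Al} T. Alexandre, \emph{Vanishing results for the coherent cohomology of automorphic vector bundles over the Siegel variety in positive characteristic}, arXiv:2202.06691.
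\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[Da]{Da} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020).
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[DK]{DK} F. Diamond and P. Kassaei, \emph{Minimal weights of Hilbert modular forms in characteristic $p$}, Compos. Math. 153 (2017).
\bibitem[GK18]{GK18} W. Goldring and J.-S. Koskivirta, \emph{Automorphic vector bundles with global sections on $G$-{\tt Zip}$^{\mathcal Z}$-schemes}, Compos. Math. 154 (2018).
\bibitem[GK22]{GK22} W. Goldring and J.-S. Koskivirta, \emph{Divisibility of mod $p$ automorphic forms and the cone conjecture for certain Shimura varieties of Hodge-type}, arXiv:2211.16817.
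\bibitem[HK]{HK} P. Hamacher and W. Kim, \emph{$l$-adic \'etale cohomology of Shimura varieties of Hodge type with non-trivial coefficients}, Math. Ann. 375 (2019).
\bibitem[IK]{IK} N. Imai and J.-S. Koskivirta, \emph{Automorphic vector bundles on the stack of $G$-zips}, Forum Math. Sigma 9 (2021).
\bibitem[Kim]{Kim} W. Kim, \emph{On central leaves of Hodge-type Shimura varieties with parahoric level structure}, Math. Z. 291 (2019).
\bibitem[Kis10]{Kis10} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Kis17]{Kis17} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Kos19]{Kos19} J.-S. Koskivirta, \emph{Automorphic forms on the stack of $G$-zips}, Results Math. 74 (2019), arXiv:1810.05255.
\bibitem[Kos24]{Kos24} J.-S. Koskivirta, \emph{The cone conjecture for vector-valued Siegel automorphic forms}, arXiv:2403.16093.
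\bibitem[KW]{KW} J.-S. Koskivirta and T. Wedhorn, \emph{Generalized $\mu$-ordinary Hasse invariants}, J. Algebra 502 (2018).
\bibitem[KS]{KS} A. Kret and S. W. Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[MP]{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[Pi]{Pi} V. Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. 169 (2020).
\bibitem[TX]{TX} Y. Tian and L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[Ts]{Ts} R. Tsushima, \emph{An explicit dimension formula for the spaces of generalized automorphic forms with respect to $Sp(2,\ZZ)$}, Proc. Japan Acad. Ser. A 59 (1983).
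\bibitem[Wo]{Wo} D. Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv:1310.6444.
\bibitem[XZ]{XZ} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Zh]{Zh} C. Zhang, \emph{Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. 70 (2018).
\end{thebibliography}

\end{document}
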